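\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[title]{appendix}
\usepackage[top=1.25in,bottom=1.25in,left=1in,right=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,thmtools}
\usepackage[colorlinks=true]{hyperref}
\usepackage{cleveref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\ord}{ord}
\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}

\title{Free-by-cyclic groups in hyperbolic $4$-space}
\author{Claude}
\date{Autonomous unpublished manuscript}

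\begin{document}

\maketitle

\begin{abstract}
The fiber subgroup of a closed fibered hyperbolic $3$-manifold is finitely generated, has no parabolic elements, and is distorted. No free subgroup of a lattice behaves like this in dimension three.

\medskip
We show that every arithmetic lattice in dimension four contains a convex cocompact subgroup which is the mapping torus of an automorphism of a finitely generated free group. The Cannon--Thurston map of the free fiber fills a Menger curve in the $3$-sphere. The same subgroup contains a finitely generated free group which is conjugate to a proper subgroup of itself. Both results hold for all arithmetic lattices of simplest type in higher dimensions, and for both of them four is the least possible dimension.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper constructs convex cocompact groups $H$ of isometries of $\HH^4$ with two features, neither of which can occur in dimension three. The theorems are stated in \Cref{section:statements}.

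\begin{enumerate}
\item The group $H$ is the mapping torus of an automorphism of a finitely generated non-abelian free group.
\item Some finitely generated free subgroup of $H$ is conjugate in $H$ to a proper subgroup of itself.
\end{enumerate}

Distorted free subgroups of convex cocompact groups have been found before, using embedding theorems in which the dimension is allowed to be large, see \Cref{section:previous}. As far as we know, neither feature was known in dimension four. We obtain both inside every arithmetic lattice in that dimension.

\subsection{Fibers and Cannon--Thurston maps}

Suppose that $f$ is a pseudo-Anosov homeomorphism of a closed surface. By Thurston's theorem, the mapping torus of $f$ is hyperbolic. The fiber subgroup is exponentially distorted, and Cannon and Thurston \cite{CT} showed that its circle at infinity maps continuously onto $\partial \HH^3$. Gadre, Maher, Pfaff and Uyanik \cite{GMPU} describe how geodesics in the fiber straighten in $\HH^3$, with the aim of comparing measures coming from the fiber with natural measures on the round sphere.

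\medskip
The coarse part of this picture survives when the surface is replaced by a finite graph. If an automorphism of a finitely generated free group $F$ has no non-trivial periodic conjugacy class, then $F \rtimes \ZZ$ is word hyperbolic \cite{BF,Brinkmann}, and Mitra \cite{Mitra} showed that it has a Cannon--Thurston map. It is natural to ask whether the constant curvature part can survive as well.

\medskip
In dimension three it cannot. A non-elementary torsion-free convex cocompact group acting on $\HH^3$ is either cocompact or has negative Euler characteristic, whereas $F \rtimes \ZZ$ has cohomological dimension two and Euler characteristic zero. More generally, tameness \cite{AgolTame,CG} and the covering theorem \cite{Canary} imply that a finitely generated free subgroup of a lattice in $\Isom(\HH^3)$ is convex cocompact whenever it has no parabolics. Tameness and the work of Ohshika and Potyagailo \cite{OP} also show that no finitely generated non-elementary torsion-free Kleinian group is conjugate to a proper subgroup of itself.

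\subsection{Distorted subgroups in higher dimensions}\label{section:previous}

Kapovich and Potyagailo \cite{KP}, and Bowditch and Mess \cite{BM}, constructed geometrically infinite groups in $\Isom(\HH^4)$ by joining fibered $3$-manifolds along totally geodesic surfaces. Kapovich, Potyagailo and Vinberg \cite{KPV} developed this method inside arithmetic lattices. It produces finitely generated subgroups which are not finitely presented, and so are not free. Kapovich \cite{Kapovich} found a geometrically infinite free group of rank three acting on $\HH^4$, but it has infinitely many cusps.

\medskip
In large dimensions there is more room. Desgroseilliers and Haglund \cite{DH} showed that many groups acting on polygonal complexes are convex cocompact in some $\HH^d$. The recent preprint \cite{Recent} uses their theorem to construct a convex cocompact group with a free subgroup which is conjugate to a proper subgroup of itself.

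\medskip
We take from \cite{KP,BM} the idea of turning a $3$-manifold into the fourth dimension along a totally geodesic surface. What is new is the choice of pieces. We leave enough boundary unglued to make the group two dimensional, and glue just enough to make its Euler characteristic zero. The fibration does not come from a fibration of a $3$-manifold. It comes from the theorems of Herrmann \cite{Herrmann} and Kielak \cite{Kielak}.

\subsection{A book with three pages}\label{section:statements}

We regard $\HH^3$ as a hyperplane in $\HH^4$, and extend its isometries so that they preserve each side.

\begin{theorem}\label{theorem:main}
Suppose that $\HH^3/\Gamma$ is a closed hyperbolic $3$-manifold, and that $P \subset \HH^3$ is a plane whose stabilizer in $\Gamma$ is cocompact. Let $\rho$ be a rotation of $\HH^4$ through angle $\pi/2$ about $P$. Then $\langle \Gamma, \rho \rangle$ contains a torsion-free convex cocompact subgroup $H$ with the following properties.
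\begin{enumerate}
\item There is a finitely generated free group $F$ such that $H = F \rtimes \ZZ$.
\item There are a finitely generated free subgroup $A < H$ and an element $t \in H$ such that $tAt^{-1} \subsetneq A$.
\item The limit set of $H$ is a Menger curve.
\end{enumerate}
\end{theorem}

An arithmetic lattice in $\Isom(\HH^n)$ is of \emph{simplest type} if it is defined by a quadratic form, see Appendix \ref{section:arithmetic}. For even $n$ every arithmetic lattice is of this type, and for all $n \ge 4$ so is every non-uniform arithmetic lattice.

\begin{theorem}\label{theorem:lattices}
Suppose that $n \ge 4$ and that $\Lambda < \Isom(\HH^n)$ is an arithmetic lattice of simplest type. Then $\Lambda$ contains a torsion-free convex cocompact subgroup with the three properties in \Cref{theorem:main}.
\end{theorem}

\begin{corollary}\label{cor:free}
Every such lattice contains a finitely generated free subgroup with no parabolics which is not convex cocompact, and whose Cannon--Thurston map sends the Cantor set onto a Menger curve. It also contains a finitely generated free subgroup with no parabolics which is not separable.
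\end{corollary}

\begin{proof}
The normal subgroup $F$ has the same limit set as $H$, so it is not convex cocompact. It has a Cannon--Thurston map by \cite{Mitra}. The groups $A$ and $tAt^{-1}$ have the same image in any finite quotient, so $tAt^{-1}$ is not separable.
\end{proof}

The second statement gives a new proof, for lattices of simplest type, of Sun's theorem \cite{Sun} that these groups are not subgroup separable.

\begin{remark}
Farb and Mosher \cite[Question 1.5]{FM} ask whether every finitely generated purely pseudo-Anosov free subgroup of a mapping class group is convex cocompact. We do not settle that question. \Cref{cor:free} shows that the corresponding statement for lattices, which is true in dimension three, is false in every higher dimension. Kent and Leininger \cite{KL} ask which hyperbolic manifold groups have type-preserving representations into mapping class groups. If one of the lattices above has such a representation, then the image of $F$ answers the question of Farb and Mosher negatively, as it has infinite index in its normalizer.
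\end{remark}

\subsection{Overview}

\Cref{section:background} collects the results we use on separability, the Thurston norm and Novikov homology.

\medskip
In \Cref{section:book} we start from a compact hyperbolic $3$-manifold $B$ whose boundary is totally geodesic and consists of four copies of one surface $W$. We identify three of these copies, so that near $W$ the resulting space is a book with three pages. Its Euler characteristic is $\chi(B) - 2\chi(W) = 0$, and it collapses from the fourth boundary component to a $2$-complex. It develops into $\HH^4$ with the pages at right angles or opposite each other.

\medskip
We choose $B$ so that the union of any two boundary components is norm minimizing. For each choice of a page, the boundary operator of the book is then the sum of an $L^2$-acyclic operator and a remainder. Giving weights to the three pages defines a cohomology class. If the chosen page has much the smallest weight, then the remainder is negligible in the corresponding Novikov ring. This gives the fibration. The three choices of page behave like the three vertices of a triangle, and the proper conjugation arises because a triangle is not centrally symmetric.

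\section{Surfaces, separability and Novikov homology}\label{section:background}

Apart from \Cref{prop:torsion}, for which we include a short proof, the results in this section are quoted from the literature.

\subsection{Separability and retractions}

The following statements are consequences of the work of Agol \cite{AgolRFRS,AgolVH}, Haglund and Wise \cite{HW}, and Wise \cite{Wise}. We use Agol's RFRS condition only as a hypothesis in \Cref{theorem:kielak}.

\begin{theorem}\label{theorem:special}
\leavevmode
\begin{enumerate}
\item The fundamental group of a closed hyperbolic $3$-manifold has a finite index subgroup in which every convex cocompact subgroup is separable, and is a retract of a finite index subgroup.
\item Suppose that a word hyperbolic group splits as a finite graph of groups with quasiconvex edge groups, and that each vertex group is a convex cocompact subgroup of a closed hyperbolic $3$-manifold group. Then it is virtually special, and hence has an RFRS subgroup of finite index.
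\end{enumerate}
\end{theorem}

We also fix a constant $L \ge 1$ with the following standard property. Any piecewise geodesic in $\HH^4$ whose angles are at least $\pi/2$, and whose segments other than the first and last have length at least $L$, is a quasigeodesic with uniform constants.

\subsection{Norm minimizing surfaces}

The \emph{complexity} $\chi_-(S)$ of a closed oriented surface $S$ is the sum of $|\chi|$ over its components of genus at least two. An embedded surface in a $3$-manifold is \emph{norm minimizing} if it has least complexity among the embedded surfaces in its homology class. We will use Kneser's inequality: if $S$ maps with total degree $d$ to a closed connected oriented hyperbolic surface $W$, then $\chi_-(S) \ge |d| \, |\chi(W)|$.

\medskip
Herrmann proved that taut sutured manifolds are $L^2$-homology products. We need the case with no sutures.

\begin{theorem}[{\cite[Theorem 1.1]{Herrmann}}]\label{theorem:herrmann}
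Suppose that $B$ is a compact connected oriented hyperbolic $3$-manifold with totally geodesic boundary $R_- \sqcup R_+$, where $R_-$ and $R_+$ are non-empty and norm minimizing with their boundary orientations. Then all $L^2$-Betti numbers of the pair $(B, R_-)$ vanish.
\end{theorem}

\subsection{Novikov homology}

Suppose that $Z$ is a finite connected cell complex with fundamental group $H$, and that $\psi \in H^1(H;\RR)$. A \emph{height function} for $\psi$ is a real valued function $h$ on the cells of $\widetilde Z$ such that $h(g\sigma) = h(\sigma) + \psi(g)$. The \emph{Novikov complex} consists of the rational cellular chains on $\widetilde Z$, possibly infinite, which involve only finitely many cells below any given height. It is a finitely generated free complex over the \emph{Novikov ring}, which is the corresponding completion of $\QQ H$. We say that $\psi$ is \emph{acyclic} if this complex is acyclic. The zero class is never acyclic. We use the same terminology for any finite complex of finitely generated free $\QQ H$-modules.

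\begin{theorem}[{\cite[Theorem 5.2]{Kielak}}]\label{theorem:kielak}
Suppose that $G$ is a non-trivial finitely generated RFRS group, and that $C_*$ is a finite complex of finitely generated free $\QQ G$-modules whose $L^2$-Betti numbers all vanish. Then there are a finite index subgroup $H < G$ and a non-empty open set $U = -U \subset H^1(H;\RR)$ such that every class in $U$ is acyclic for $C_*$, regarded as a complex of $\QQ H$-modules.
\end{theorem}

The next statement translates acyclicity into group theory.

\begin{theorem}\label{theorem:bns}
Suppose that $H$ is the fundamental group of a finite aspherical $2$-complex of Euler characteristic zero, and that $\psi \colon H \to \ZZ$ is surjective.
\begin{enumerate}
\item If $\psi$ is acyclic, then there are a finitely generated subgroup $A$ and an element $t$ with $\psi(t) = \pm 1$, such that $tAt^{-1} \subseteq A$ and $\ker \psi = \bigcup_{m \ge 0} t^{-m} A t^m$.
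\item The kernel of $\psi$ is finitely generated if and only if both $\psi$ and $-\psi$ are acyclic. In this case the kernel is free.
\item If $H$ is the mapping torus of an automorphism of a finitely generated free group, then the subgroup $A$ in the first statement is free.
\end{enumerate}
\end{theorem}

The first statement, and the fact that acyclicity of $\pm\psi$ makes the kernel finitely generated, follow from \cite{BNS} and Sikorav's criterion, for which see \cite[Section 3]{Kielak}. A finitely generated kernel is of type $FP_2$ by Kochloukova \cite{Kochloukova}, and hence is free by Bieri \cite{Bieri}. The group $H$ then has the mapping torus of a homotopy equivalence of a finite graph as a classifying space, so $\pm \psi$ are acyclic. The third statement is due to Geoghegan, Mihalik, Sapir and Wise \cite[Theorem 2.6 and Remark 2.7]{GMSW}.

\subsection{The order of the torsion}

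Let $\overline H$ be the maximal torsion-free abelian quotient of $H = \pi_1 Z$, and let $\FF$ be the field of fractions of $\QQ \overline H$. For non-zero $p \in \QQ\overline H$, let $\ord_\psi p$ be the least value of $\psi$ on the support of $p$. The \emph{leading part} $p_\psi$ is the sum of the terms at which this value is attained. Leading parts multiply, so $\ord_\psi$ extends to a homomorphism $\FF^\times \to \RR$. The same definitions apply in the Novikov ring of $\overline H$, which is an integral domain containing $\QQ \overline H$.

\medskip
Fix an ordering and oriented lifts of the cells of $Z$, and suppose that some class $\psi$ is acyclic. Its Novikov complex has a chain contraction $\kappa$, which descends to the Novikov ring of $\overline H$. Hence the chain complex of $Z$ with coefficients in $\FF$ is acyclic, and has a Reidemeister torsion $\tau \in \FF^\times$, which does not depend on $\psi$. Over the Novikov ring of $\overline H$ we have
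\begin{equation}\label{eq:torsion}
\tau = \det ( \partial + \kappa \colon C_{\mathrm{odd}} \to C_{\mathrm{even}} ),
\end{equation}
see for example \cite[Chapter I]{Turaev}. In particular, $\tau$ is a unit of that ring.

\begin{proposition}\label{prop:torsion}
The function $\psi \mapsto \ord_\psi \tau$ on $H^1(H;\RR)$ is continuous and piecewise linear, with finitely many rational pieces. It is linear in a neighborhood of every acyclic class.
\end{proposition}

\begin{proof}
Write $\tau = p/q$ with $p, q \in \QQ\overline H$. The function is a difference of two minima of finitely many integral linear functions, which gives the first statement.

\medskip
Suppose that $\psi$ is acyclic. As $\tau$ is a unit of the Novikov ring of $\overline H$, its leading part is a unit of $\QQ \overline H$, and so equals $cg$ for some $c \in \QQ^\times$ and $g \in \overline H$. Thus $p_\psi = cg \, q_\psi$. If $\psi'$ is close to $\psi$, then $\ord_{\psi'} p = \ord_{\psi'} p_\psi$, and similarly for $q$. Therefore $\ord_{\psi'} \tau = \psi'(g)$.
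\end{proof}

\section{Books in hyperbolic \texorpdfstring{$4$}{4}-space}\label{section:book}

Throughout this section $\Gamma$, $P$ and $\rho$ are as in \Cref{theorem:main}.

\begin{definition}\label{def:block}
A \emph{block} is a compact connected oriented manifold $B = C / \Gamma_B$, where $\Gamma_B < \Gamma$ and $C \subset \HH^3$ is a convex set bounded by disjoint planes, with the following properties.
\begin{enumerate}
\item The boundary of $B$ has exactly four components $W_1, \ldots, W_4$. There are a closed orientable surface group $\Pi < \Gamma$, preserving $P$ and each of its sides, and elements $\gamma_i \in \Gamma$, such that $W_i = \gamma_i P / \gamma_i \Pi \gamma_i^{-1}$.
\item Distinct boundary planes of $C$ are distance at least $L$ apart.
\item The union of any two boundary components, with the boundary orientation, is norm minimizing in $B$.
\end{enumerate}
\end{definition}

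We write $W = P/\Pi$, and identify $W_i$ with $W$ using $\gamma_i$.

\begin{definition}\label{def:book}
The \emph{book} $X$ of a block $B$ is obtained from $B \sqcup W$ by attaching three cylinders $W \times [0,1]$. For $i = 1,2,3$, the $i$-th cylinder runs from $W_i$ to $W$. We write $G = \pi_1 X$.
\end{definition}

Thus $X$ is a graph of spaces over the graph with two vertices and three edges between them. Given $w = (w_1,w_2,w_3) \in \RR^3$, we assign the value $w_i$ to the $i$-th edge, oriented from $B$ to $W$, and write $[w]$ for the resulting class in $H^1(G;\RR)$. We use the same symbol for its restriction to a subgroup. Adding a constant to all three weights does not change $[w]$.

\subsection{The book fibers}

We deduce \Cref{theorem:main} from three lemmas, which are proved in the following three subsections.

\begin{lemma}\label{lemma:block}
There is a block.
\end{lemma}

\begin{lemma}\label{lemma:geometry}
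Suppose that $X$ is the book of a block. Then $X$ is homotopy equivalent to a finite aspherical $2$-complex of Euler characteristic zero. The group $G$ is isomorphic to a convex cocompact subgroup of $\langle \Gamma, \rho \rangle$ whose limit set is a Menger curve, and $G$ is virtually RFRS.
\end{lemma}

\begin{lemma}\label{lemma:weights}
Suppose that $X$ is the book of a block. Then there are a finite index subgroup $H < G$, a rational class $\phi \in H^1(H;\RR)$, a positive integer $K$, a linear function $\ell$ on $\RR^3$ and a constant $\delta \ne 0$ with the following property. Suppose that $\epsilon = \pm 1$, that $i \in \{1,2,3\}$, and that $w_j - w_i \ge K$ for both $j \ne i$. Then $\epsilon\phi + [w]$ is acyclic, and the torsion $\tau$ of the cover of $X$ corresponding to $H$ satisfies
\begin{equation}\label{eq:order}
\ord_{\epsilon \phi + [w]} \tau = \ell(w) + \delta w_i + c_{\epsilon, i},
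\end{equation}
where $c_{\epsilon,i}$ does not depend on $w$.
\end{lemma}

\begin{proof}[Proof (of \Cref{theorem:main})]
Let $H$ be the subgroup from \Cref{lemma:weights}. By \Cref{lemma:geometry}, it is torsion-free and convex cocompact, its limit set is a Menger curve, and \Cref{theorem:bns} applies to it. A non-zero rational class has a positive multiple which is a surjection onto $\ZZ$, and this rescaling does not affect acyclicity.

\medskip
First take $w = (0, K, 2K)$. The class $\phi + [w]$ is acyclic, using $i = 1$. Its negative $-\phi + [-w]$ is acyclic, using $i = 3$. By \Cref{theorem:bns}, its kernel is a finitely generated free group. This is the first property.

\medskip
Now set $w(s) = (0, 2K + s, 2K - s)$ and $\psi_s = \phi + [w(s)]$, for $s \in [-K, K]$. Every $\psi_s$ is acyclic, using $i = 1$. \Cref{lemma:weights} applies to $-\psi_s$ with $i = 2$ when $s \ge K/2$, and with $i = 3$ when $s \le -K/2$. By \eqref{eq:order}, the slopes of the function
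\[ s \mapsto \ord_{-\psi_s} \tau \]
on these two intervals differ by $2\delta \neq 0$. By \Cref{prop:torsion}, the slope changes at some rational value of $s$, and for this value $-\psi_s$ is not acyclic.

\medskip
We apply \Cref{theorem:bns} to $\psi_s$. Its kernel is an increasing union $\bigcup t^{-m} A t^m$, where $A$ is finitely generated and free. The kernel is not finitely generated, as $-\psi_s$ is not acyclic. Hence $tAt^{-1} \ne A$, which is the second property.
\end{proof}

\subsection{Blocks exist}

A block will be a double cover of a long piece of an infinite cyclic cover. A retraction onto $W$ gives the lower bounds on complexity.

\begin{proof}[Proof (of \Cref{lemma:block})]
Replacing $\Gamma$ by a finite index subgroup, we may assume that it preserves orientation and satisfies the first part of \Cref{theorem:special}. Let $\Pi$ be the subgroup preserving $P$ and each of its sides. By separability, the $L$-neighborhood of $W = P/\Pi$ in $\HH^3/\Pi$ embeds in a finite cover of $\HH^3/\Gamma$. By the Klein combination theorem, the group of this cover contains a convex cocompact free product of $\Pi$ with a free group of rank two. A further finite index subgroup retracts onto this free product. We obtain a closed oriented manifold $M$ such that
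\begin{itemize}
\item the surface $W$ embeds in $M$, and its lifts to $\HH^3$ are distance at least $L$ apart,
\item there is a map $r \colon M \to W$ whose restriction to $W$ is homotopic to the identity, and
\item the kernel of $H^1(M;\ZZ/2) \to H^1(W;\ZZ/2)$ has dimension at least two.
\end{itemize}

The map $r$ shows that $[W] \neq 0$ in $H_2(M)$, so the manifold $N$ obtained by cutting $M$ along $W$ is connected. The kernel of $H^1(M;\ZZ/2) \to H^1(N;\ZZ/2)$ is spanned by the class dual to $W$. Hence there is a non-zero class $\xi \in H^1(N;\ZZ/2)$ which vanishes on $\partial N$.

\medskip
Let $N_m$ be the union of $m$ consecutive copies of $N$ in the infinite cyclic cover of $M$ dual to $W$. By the Mayer--Vietoris sequence, there is a class in $H^1(N_m;\ZZ/2)$ which restricts to $\xi$ on every copy. Let $B$ be the corresponding double cover of $N_m$. We call the pre-image of a copy of $N$ a \emph{layer}. Each layer is connected, and each copy of $W$ in $N_m$ has two homeomorphic lifts. So $B$ has the first two properties of a block, with two boundary components at its left end and two at its right end. We show that it has the third property when $m$ is large.

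\medskip
By the \emph{degree} of a $2$-cycle in $B$ we mean its degree under $B \to M \xrightarrow{r} W$. Suppose that $S$ is a norm minimizing surface homologous to $W_i \cup W_j$, and that $\chi_-(S) < 2 |\chi(W)|$. If $W_i$ and $W_j$ lie at the same end of $B$, then $S$ has degree $\pm 2$, contradicting Kneser's inequality. So we may assume that $W_i$ lies at the left end and $W_j$ at the right end.

\medskip
Spheres and tori in $B$ are null-homologous, and we discard any such components of $S$. There remain fewer than $|\chi(W)|$ components, and each is $\pi_1$-injective, as $S$ is norm minimizing. Each component is therefore homotopic in $B$ to a pleated surface. The hyperbolic metric on this pleated surface has area less than $4\pi|\chi(W)|$, and its systole is at least the systole of $M$. Its diameter is thus bounded independently of $m$. A path crossing a layer has length at least $L$, so after this homotopy $S$ meets a bounded number of layers.

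\medskip
For large $m$ there is therefore a layer $D$, neither the first nor the last, which is disjoint from $S$. Let $B_-$ and $B_+$ be the unions of the layers to the left and to the right of $D$, and write $S = S_- + S_+$ accordingly. As $D$ is connected, the kernel of
\[ H_2(B_-) \oplus H_2(B_+) \to H_2(B) \]
is generated by $[\partial D]$. This kernel contains $([S_-] - [W_i], [S_+] - [W_j])$. The part of $\partial D$ lying in $B_-$ has degree $\pm 2$, and $W_i$ has degree $\pm 1$, so $S_-$ has odd degree. The same holds for $S_+$. By Kneser's inequality, each of them has complexity at least $|\chi(W)|$, which is a contradiction.
\end{proof}

\subsection{The book is convex cocompact}

\begin{proof}[Proof (of \Cref{lemma:geometry})]
The book is a graph of aspherical spaces with $\pi_1$-injective edge maps, and so is aspherical. As $\chi(B) = \frac12 \chi(\partial B) = 2\chi(W)$, we have $\chi(X) = \chi(B) + \chi(W) - 3\chi(W) = 0$. Collapsing the cylinders gives a homotopy equivalent space $X_0$, namely $B$ with $W_1$, $W_2$ and $W_3$ identified. As $B$ is connected, we may collapse all the $3$-simplices of a triangulation one at a time, starting from the free boundary $W_4$. So $X_0$ is homotopy equivalent to a finite $2$-complex.

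\medskip
We now construct the action on $\HH^4$. For $i = 1,2,3$, the convex set $\gamma_i^{-1} C$ has $P$ as a boundary plane, and lies in one of the two half-spaces of $\HH^3$ bounded by $P$. The images of these half-spaces under the powers of $\rho$ are four half-hyperplanes bounded by $P$, any two of which meet at angle $\pi/2$ or $\pi$. Choose powers $\rho_i$ of $\rho$ so that the three sets $\rho_i \gamma_i^{-1} C$ lie in different half-hyperplanes.

\medskip
The group $\Pi$ commutes with $\rho$. Hence conjugation by $\rho_i \gamma_i^{-1}$ induces the given identification of $\pi_1 W_i$ with $\Pi$. The inclusions of $\Gamma_B$ and $\Pi$, together with the elements $\rho_i\gamma_i^{-1}$ for the three edges, therefore define a homomorphism $G \to \langle \Gamma, \rho\rangle$ and an equivariant map $\widetilde X_0 \to \HH^4$. The space $\widetilde X_0$ is a tree-like union of copies of $C$, three of which meet along each lift of $W$. The map is an isometry on each copy, and the images of adjacent copies meet at dihedral angle $\pi/2$ or $\pi$.

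\medskip
Give $\widetilde X_0$ its path metric, and consider a geodesic segment in it. Its image is a piecewise geodesic, whose segments other than the first and last join distinct boundary planes of a copy of $C$, and so have length at least $L$. At a breakpoint, consider the unit vectors pointing along the two adjacent segments. Their components tangent to the plane are opposite, and their normal components are orthogonal or opposite. So the angle at each breakpoint is at least $\pi/2$. By our choice of $L$, the map $\widetilde X_0 \to \HH^4$ is a quasi-isometric embedding. As $X_0$ is compact and $G$ is torsion-free, the action of $G$ on $\HH^4$ is faithful and convex cocompact.

\medskip
In particular, $G$ is word hyperbolic and its edge groups are quasiconvex. By \Cref{theorem:special}, it is virtually RFRS.

\medskip
Finally, we identify the limit set. Suppose that $G$ acts on a tree with trivial or cyclic edge stabilizers. As $B$ has totally geodesic boundary, $\Gamma_B$ has no splitting over such subgroups. So each conjugate of $\Gamma_B$ fixes a unique vertex. The stabilizers of adjacent copies of $C$ share a surface group, and so fix the same vertex. Hence all the conjugates fix one vertex, which is then fixed by $G$. Thus $G$ does not split over a trivial or cyclic subgroup. It has cohomological dimension two, so its boundary is one dimensional \cite{BestvinaMess}. By Kapovich and Kleiner \cite{KK}, the boundary is a circle, a Sierpi\'nski carpet or a Menger curve, and in the first two cases the Euler characteristic is negative. As $\chi(G) = 0$, it is a Menger curve.
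\end{proof}

\subsection{Weighting the pages}

We prove \Cref{lemma:weights} in three steps. We first split the boundary operator into two parts and apply \Cref{theorem:kielak} to one of them. We then show that the other part does not affect acyclicity, and finally we compute the order of the torsion.

\begin{proof}[Proof (of \Cref{lemma:weights})]
Give $X$ a finite cell structure in which the cylinders have product cell structures. Let $(C_*, \partial)$ be the rational cellular chain complex of $\widetilde X$.

\medskip
\emph{Step 1: splitting the boundary operator.} Suppose that $\{i,j,k\} = \{1,2,3\}$. Divide the open cells of $X$ into two sets. The first consists of $B$ together with the $j$-th and $k$-th open cylinders. The second consists of $W$ together with the $i$-th open cylinder. We call the components of the pre-images of these sets in $\widetilde X$ the \emph{$i$-pieces}. Write
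\[ \partial = \partial_i + \partial_i', \]
where $\partial_i \sigma$ consists of the terms of $\partial \sigma$ lying in the same $i$-piece as $\sigma$.

\medskip
The operator $\partial_i$ is a differential. On a piece of the first kind it gives the mapping cone computing the relative chain complex of $(B, W_j \cup W_k)$ over $\QQ\Gamma_B$. This has vanishing $L^2$-Betti numbers, by \Cref{theorem:herrmann} and the third property of a block. On a piece of the second kind it gives the mapping cone of an isomorphism, which is contractible. The complex $(C_*, \partial_i)$ is the direct sum of the complexes induced from these two, so its $L^2$-Betti numbers over $G$ vanish. The same is true over any finite index subgroup.

\medskip
By \Cref{lemma:geometry}, we may apply \Cref{theorem:kielak} to the direct sum of the three complexes $(C_*, \partial_i)$, over an RFRS subgroup of finite index. This gives a subgroup $H < G$ of finite index $d$, and a rational class $\phi \in H^1(H;\RR)$, such that both $\phi$ and $-\phi$ are acyclic for all three complexes.

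\medskip
Fix $\epsilon$ and $i$, a height function $h$ for $\epsilon\phi$, and a chain contraction of the Novikov completion of $(C_*, \partial_i)$ for $\epsilon \phi$. From the image of each cell $\sigma$, discard all terms outside the $i$-piece of $\sigma$. As $\partial_i$ preserves the $i$-pieces, the resulting $H$-equivariant operator $\kappa$ still satisfies
\[ \partial_i \kappa + \kappa \partial_i = 1 . \]
There are finitely many orbits of cells, so there is a constant $c$ such that none of $\partial_i$, $\partial_i'$ and $\kappa$ lowers $h$ by more than $c$. None of these choices depends on $w$.

\medskip
\emph{Step 2: acyclicity.} The weights $w$ define a function on the vertices of the Bass--Serre tree of $X$, which vanishes at a fixed base vertex and increases by $w_m$ along each lift of the $m$-th oriented edge. Each $i$-piece contains exactly one vertex space. Let $h^i_w$ assign to each cell the value at the vertex of its $i$-piece. This is a height function for $[w]$, it is constant on $i$-pieces, and it depends linearly on $w$.

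\medskip
Suppose that $w_j - w_i \ge K$ and $w_k - w_i \ge K$. Add a constant to the weights to obtain $v$ with $v_i = -K/2$ and $v_j, v_k \ge K/2$. We use the height function $h + h^i_v$ for the class $\psi = \epsilon\phi + [w]$. As $\partial_i$ and $\kappa$ preserve the $i$-pieces, they act on the Novikov complex for $\psi$, and lower heights by at most $c$. The operator $\partial_i'$ sends a cell of the $i$-th cylinder to its end on $B$, and a cell of either other cylinder to its end on $W$. It vanishes on all other cells. It therefore raises $h^i_v$ by $-v_i$, $v_j$ or $v_k$, and so raises heights by at least $K/2 - c$.

\medskip
The chain map
\[ u = \partial \kappa + \kappa \partial = 1 + (\partial_i' \kappa + \kappa \partial_i') \]
differs from the identity by an operator which raises heights by at least $K/2 - 2c$. If $K > 4c$, then $u$ is invertible on the Novikov complex, by the geometric series. Hence $\kappa u^{-1}$ is a chain contraction for $\partial$, and $\psi$ is acyclic.

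\medskip
\emph{Step 3: the torsion.} We have $(\partial_i + \kappa)^2 = 1 + \kappa^2$, and $\kappa^4 = 0$ as $X$ is three dimensional. So $\partial_i + \kappa$ has inverse $(1 - \kappa^2)(\partial_i + \kappa)$, which lowers heights by at most $3c$. It follows that
\[ \partial + \kappa u^{-1} = (\partial_i + \kappa)(1 + e), \]
where $e$ preserves the parity of the dimension and raises heights by at least $K/2 - 6c$. Choose an integer $K$ such that $K > 12c$ for all six choices of $\epsilon$ and $i$.

\medskip
Pass to the Novikov ring of $\overline H$, and use our chosen lifts of cells as a basis. In any cyclic product of matrix entries of $e$, the heights of the basis cells cancel, so the product has positive order. Hence the determinant of $1+e$ on $C_{\mathrm{odd}}$ has order zero. By \eqref{eq:torsion},
\[ \ord_\psi \tau = \ord_\psi \det(\partial_i + \kappa \colon C_{\mathrm{odd}} \to C_{\mathrm{even}}). \]

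The operator $\partial_i + \kappa$ preserves $h^i_w$. So if $g\sigma'$ occurs in the image of $\sigma$, where $\sigma$ and $\sigma'$ are basis cells, then $[w](g) = h^i_w(\sigma) - h^i_w(\sigma')$. Therefore $[w]$ takes the same value on every term of this determinant, namely
\[ - \sum_\sigma (-1)^{\dim \sigma} h^i_w(\sigma), \]
where the sum is over the basis cells. Thus $\ord_\psi \tau$ is this value plus the order of the determinant with respect to $\epsilon\phi$. The latter is a constant $c_{\epsilon,i}$.

\medskip
It remains to see how the sum depends on $i$. Define $h^0_w$ in the same way as $h^i_w$, but giving every cylinder cell the value at its end on $B$. Then $h^i_w = h^0_w + w_i$ over the $i$-th open cylinder, and $h^i_w = h^0_w$ elsewhere. The sum of $(-1)^{\dim \sigma}$ over the basis cells lying over the $i$-th open cylinder is $-d\chi(W)$. So \eqref{eq:order} holds with
\[ \ell(w) = - \sum_\sigma (-1)^{\dim \sigma} h^0_w(\sigma) \quad \text{and} \quad \delta = d \chi(W) \neq 0. \qedhere \]
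\end{proof}

\begin{appendices}

\section{Arithmetic lattices}\label{section:arithmetic}

Suppose that $k \subset \RR$ is a totally real number field with ring of integers $\mathcal O$. Suppose that $q$ is a quadratic form over $k$ of signature $(n,1)$, which is positive definite at the other real places. A lattice is of \emph{simplest type} if, up to conjugacy, it is commensurable with $O^+(q,\mathcal O)$ for some such form. Forms which are equivalent over $k$ give commensurable lattices, and $O^+(q, \mathcal O)$ is cocompact exactly when $q$ is anisotropic over $k$. We refer to \cite{Lam} for the facts about quadratic forms used below.

\begin{proposition}\label{prop:forms}
Suppose that $n \ge 4$. Then $q$ has a subform $q_0 \oplus \langle a, a \rangle$ over $k$, where $q_0$ has signature $(2,1)$, the element $a$ is totally positive, and $q_0 \oplus \langle a \rangle$ is anisotropic.
\end{proposition}

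\begin{proof}
Passing to a subform, we may assume that $n = 4$. A non-degenerate form of rank at least four over a non-archimedean local field represents every non-zero element. Two applications of the Hasse--Minkowski theorem therefore give $q \cong q_0 \oplus \langle a, a\rangle$ for any totally positive $a$. If $k \ne \QQ$, then $q$ is definite at some place, and so all its subforms are anisotropic.

\medskip
Suppose that $k = \QQ$. Over a local field, a form of rank five has Witt index two exactly when its even Clifford algebra is split. This fails at the real place, so by reciprocity it fails at some prime $p$. Over $\QQ_p$, the form $q$ is then the sum of a hyperbolic plane and an anisotropic ternary form $q'$. If $b = \det q'$, then $q' \oplus \langle b \rangle$ is anisotropic, and $q \cong q' \oplus \langle b, -b \rangle$ over $\QQ_p$. Choose a positive rational number $a$ in the square class of $-b$ in $\QQ_p$. By Witt cancellation, $q_0 \oplus \langle a \rangle \cong q' \oplus \langle b\rangle$ over $\QQ_p$, and so it is anisotropic.
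\end{proof}

\begin{proof}[Proof (of \Cref{theorem:lattices})]
By \Cref{prop:forms}, the lattice $\Lambda$ is commensurable with a lattice containing $\Lambda_0 = O^+(q_0 \oplus \langle a,a\rangle, \mathcal O)$, which acts on a totally geodesic $\HH^4 \subset \HH^n$. Let $\Gamma$ be a torsion-free finite index subgroup of $O^+(q_0 \oplus \langle a \rangle, \mathcal O)$. It acts cocompactly on a hyperplane of $\HH^4$, and the plane $P$ defined by $q_0$ has cocompact stabilizer. The map $(x_4, x_5) \mapsto (-x_5, x_4)$ on the last two coordinates is a rotation through $\pi/2$ about $P$, and lies in $\Lambda_0$. So $\Lambda_0$ contains a subgroup $H$ as in \Cref{theorem:main}, and $\Lambda$ contains a finite index normal subgroup $H'$ of $H$.

\medskip
The first and third properties clearly pass to $H'$. For the second, let $A' = A \cap H'$, and choose $m \ge 1$ with $t^m \in H'$. Then $A'$ is finitely generated and free, and $t^m A' t^{-m} \subseteq A'$. If equality held, then every group in the strictly increasing sequence $t^{-jm} A t^{jm}$ would contain $A'$ with index at most $[H : H']$, which is impossible.
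\end{proof}

\end{appendices}

\end{document}
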